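# The Herman–Yoccoz theorem in Gevrey classes: the optimal arithmetic condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $s>1$ we determine the irrational numbers $\alpha$ such that every Gevrey-$s$ circle diffeomorphism with rotation number $\alpha$ is Gevrey-$s$ conjugate to a rotation. No closeness to a rotation is assumed. The answer is a new explicit condition on the continued fraction of $\alpha$. It is strictly stronger than Yoccoz's analytic condition and Bounemoura's local Gevrey condition taken together. When it fails, we construct a Gevrey-$s$ diffeomorphism whose linearization is not even Hölder continuous.

## 1. Introduction

We identify a circle diffeomorphism with a lift, that is, an increasing diffeomorphism $f$ of $\mathbb R$ with $f-\mathrm{id}$ of period 1. Suppose that $f$ is $C^2$ and has irrational rotation number $\alpha\in(0,1)$. By Denjoy's theorem there is a circle homeomorphism $H$, unique up to right composition with a translation, such that
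$$f\circ H=H\circ R_\alpha,\qquad R_\alpha(x)=x+\alpha .$$
We call $H$ the *linearization* of $f$. The *global* problem in a regularity class asks for which $\alpha$ the map $H$ belongs to the class whenever $f$ does. The *local* problem asks the same question for $f$ close to $R_\alpha$.

Throughout, $s>1$ and $a=1/s$. A periodic function $u$ belongs to the Gevrey class $G^s$ if $|D^ku|\le A^{k+1}k!^s$ for some $A$ and all $k$. Equivalently, $|\hat u(l)|\le Ce^{-c|l|^a}$ for some $C,c>0$. A diffeomorphism $f$ is $G^s$ if $f-\mathrm{id}$ is. We write $p_n/q_n$ for the convergents of $\alpha$, with $p_0/q_0=0/1$, and put $\alpha_0=\alpha$, $\alpha_{n+1}=\{1/\alpha_n\}$.

### Known results

* **Smooth class.** The local and global problems have a positive answer exactly for Diophantine $\alpha$ (Herman [H], Yoccoz [Y1]).
* **Analytic class.** Yoccoz [Y2] showed that the local answer is the set of Brjuno numbers. The global answer is a strictly smaller set $\mathcal H$, which he described arithmetically.
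* **Gevrey classes.** Local linearization was obtained by Gramchev and Yoshino [GY]. It was then proved under the weaker condition $\sum q_n^{-a}\log q_{n+1}<\infty$ by Bounemoura and Féjoz [BF] and, for flows, by Lopes Dias and Gaivão [LG]. Finally Bounemoura [B] obtained it on the set
$$\mathcal R_s=\{\alpha:\ \log q_{n+1}=o(q_n^a)\},$$
which is the exact condition for solving the linearized equation in $G^s$.

These Gevrey results are perturbative. To my knowledge the global problem has remained open for every $s>1$. We solve it.

### New results

**Definition.** A *test sequence* for $(\alpha,s)$ is a sequence with $t_0>0$ and
$$t_{n+1}=\Phi_n(t_n),\qquad \Phi_n(t)=t\,\min\{1/\alpha_n,\ \exp(t^{a})\}.$$
An index $n$ is a *defect* of the sequence if $1/\alpha_n>\exp(t_n^a)$. We say that $\alpha\in\mathcal H_s$ if every test sequence has only finitely many defects.

**Theorem A.** *For $s>1$ and irrational $\alpha\in(0,1)$, the following are equivalent.*

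1. *$\alpha\in\mathcal H_s$.*
2. *The linearization of every $G^s$ circle diffeomorphism with rotation number $\alpha$ is a $G^s$ diffeomorphism.*
3. *The linearization of every such diffeomorphism is Hölder continuous.*

Sufficiency rests on the next two theorems. Put
$$g_n=f^{q_n}-p_n,\qquad m_n=|g_n-\mathrm{id}|,\qquad M_n=\max m_n .$$

**Theorem B.** *Let $f$ be a $G^s$ circle diffeomorphism with any irrational rotation number. There are $C,c>0$ such that, for all large $n$ and all $x$,*
$$\Big|\frac{m_{n+1}(x)}{m_n(x)}-\alpha_{n+1}\Big|\le CM_n^{1/2}\alpha_{n+1}+C\exp(-cM_n^{-a}).$$

**Theorem C.** *Let $f$ be a $G^s$ circle diffeomorphism with rotation number in $\mathcal R_s$. If $H$ is a $C^1$ diffeomorphism, then $H$ is $G^s$. If moreover $f$ is analytic, so is $H$.*

The last theorem compares the new condition with the known ones.

**Theorem D.**

1. *If $\log q_{n+1}=O((\log q_n)^c)$ for some $c$, then $\alpha\in\mathcal H_s$ for every $s>1$. This covers all Diophantine numbers and some Liouville numbers.*
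2. *$\mathcal H_s\subset\mathcal H\cap\mathcal R_s$, and $\mathcal H_s\subset\mathcal H_{s'}$ for $1<s'<s$.*
3. *There is $\alpha\notin\mathcal H_s$ that belongs to $\mathcal H$, to $\mathcal H_{s'}$ for all $1<s'<s$, and to $\mathcal R_{s''}$ for all $s''>1$.*

### Method and credit

The key idea of [B], which builds on Moser [Mo] and Popov [P], is to approximate Gevrey maps by analytic ones at exactly the rate that matches the small divisors. Up to an error $e^{-L}$, a $G^s$ map is analytic at width about $L^{1-s}$, and at that width frequencies of order $L^s$ are damped by the same factor.

We apply this balance at the geometric frequency $1/M_n$, which can be far smaller than $q_{n+1}$. This gives Theorem B, and the same scales give the counterexamples. Theorem C uses the balance in a Newton scheme.

To reach the required width we first improve the exponent $1/2$ in Yoccoz's distortion bounds to any exponent below 1. For this we use the interpolating vector fields of Gelfreich and Vieiro [GV]. The dichotomy at the end of Section 4 is Yoccoz's [Y1]. The averaged conjugacy in Section 5 is Herman's [H]. Perturbations that vanish along an orbit, as in Section 7, go back to Mather [Ma] and Forni [F] for twist maps.

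Apart from classical facts, the only results used without proof are estimates (Y1) and (Y2) below.

## 2. Preliminaries

### Arithmetic

Put $\beta_{-1}=1$ and $\beta_n=(-1)^n(q_n\alpha-p_n)=\alpha_0\cdots\alpha_n$. Then
$$\tfrac12<q_{n+1}\beta_n<1,\qquad \beta_{n+2}<\tfrac12\beta_n .$$
The points $j\alpha$, $0\le j<q_{n+1}$, cut $\mathbb R/\mathbb Z$ into arcs with lengths in $[\beta_n,2\beta_n)$.

Each $\Phi_n$ is an increasing homeomorphism of $(0,\infty)$. So the value of a test sequence can be prescribed at any one index. Every test sequence increases to infinity, because $\alpha_n\alpha_{n+1}<1/2$.

The quantity $t_n\beta_{n-1}$ is non-increasing, and it drops from $n$ to $n+1$ only when $n$ is a defect. Hence, if $n<n'$ are consecutive defects,
$$\beta_n<e^{-t_n^a},\qquad t_{n'}\ge t_ne^{t_n^a},\qquad t_{n'}\beta_{n'-1}=t_ne^{t_n^a}\beta_n. \tag{2.1}$$

It also follows that $t_n\le2t_0q_n$. If $\alpha\in\mathcal H_s$, then for every $t_0>0$ we have $\log(1/\alpha_n)\le(2t_0q_n)^a$ for large $n$. Since $\log q_{n+1}=\log q_n+\log(1/\alpha_n)+O(1)$, we get
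$$\mathcal H_s\subset\mathcal R_s. \tag{2.2}$$

### Calculus

By the chain rule, $D^r(u\circ v)$ is a linear combination of terms $(D^ku\circ v)\,D^{d_1}v\cdots D^{d_k}v$ with $d_i\ge1$ and $\sum d_i=r$. In particular, if $|D^k\log Dv|\le C\kappa^k$ for $1\le k<d$, then
$$|D^dv|\le C'\,Dv\,\kappa^{d-1}. \tag{2.3}$$

We use the Landau–Kolmogorov interpolation inequality in the following form.

**(I)** If $|D^ku|\le C_k$ on $[0,1]$ for all $k\ge0$, and $|u|\le\eta$, then $|D^ru|\le C\eta^{1-\epsilon}$. Here $r\geq 0$ and $\epsilon\in(0,1)$ are arbitrary, and $C$ depends only on $r$, $\epsilon$ and $(C_k)$.

### Real bounds

Let $f$ be $C^\infty$ with irrational rotation number. Its invariant measure is given by $\mu_f([x,y])=H^{-1}(y)-H^{-1}(x)$. Thus $M_n$ is the largest length of an interval of measure $\beta_n$, and $M_n$ decreases to 0. Also $\int_0^1 m_n\,d\mu_f=\beta_n$.

Let $J_n(z)$ be the closed interval with endpoints $g_n^{-1}(z)$ and $g_n(z)$. The spacing of the points $j\alpha$ gives
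$$\sum_{0\le j<q_{n+1}}m_n(f^jx)\le1, \tag{2.4}$$
$$\text{for all }x,z\text{ there is }0\le j<q_{n+1}\text{ with }f^jx\in J_n(z)+\mathbb Z. \tag{2.5}$$

Yoccoz [Y1] proved the following, with no arithmetic assumption (see also [EFK, §2.3]):
$$|D^r\log Df^j|\le C_r\big(M_n^{1/2}/m_n\big)^r\qquad(r\ge1,\ 0\le j\le q_{n+1}), \tag{Y1}$$
$$|\log Dg_n|\le CM_n^{1/2}. \tag{Y2}$$

In Sections 2–4, $n$ is large. Constants may depend on $f$ and on fixed parameters, but never on $n$, $j$ or $x$. We write $u\approx v$ for $u=v(1+O(M_n^{1/2}))$.

**Lemma 2.1.** *Let $0\le j\le q_{n+1}$ and $k\ge n$.*

(a) *If $|y-x|\le Km_n(x)$ with $K$ fixed, then $m_n(y)\approx m_n(x)$ and $Df^j(y)\approx Df^j(x)$.*

(b) *$m_k\le2m_n$ and $m_k(f^jx)\approx Df^j(x)\,m_k(x)$, uniformly in $k$.*

(c) *$m_k/m_n\le2M_k/M_n$ and $M_{n+2}\le\frac23M_n$.*

*Proof.* For (a), integrate (Y2), and then (Y1) with $r=1$.

For (b), note that $g_k(x)\in J_n(x)$, and that both halves of $J_n(x)$ have length $\approx m_n(x)$ by (Y2). Then apply the mean value theorem and (a).

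For (c), choose $z$ with $m_n(z)=M_n$, and $j$ as in (2.5). By (b) and (a),
$$m_k(x)/m_n(x)\approx m_k(f^jx)/M_n\le M_k/M_n .$$
Finally, the longest interval $J_{n+2}(x)$ has length at least $\frac32M_{n+2}$ and measure $2\beta_{n+2}<\beta_n$. ∎

## 3. Distortion bounds with exponent close to one

**Proposition 3.1.** *Let $f$ be $C^\infty$ with irrational rotation number, and let $0<\theta<1$. Then*
$$|D^r\log Df^j|\le C_r\big(M_n^\theta/m_n\big)^r\qquad(r\ge1,\ 0\le j\le q_{n+1}). \tag{3.1}$$
*Moreover, there is $c>0$ such that, for large $n$,*
$$\tfrac12\le m_n(y)/m_n(x)\le2\quad\text{whenever }|y-x|\le cM_n^{-\theta}m_n(x). \tag{3.2}$$

*Proof.* Fix $r_0\geq1$. We prove (3.1) for $r\le r_0$. Put $\epsilon=(1-\theta)/2$ and $\lambda=M_n^{1/4}$. Fix an integer $N\ge4r_0/\epsilon$, so that $\lambda^{N\epsilon}\le M_n^{r_0}$.

**Step 1: a vector field.** Let $w$ be a product of fixed powers of $\lambda$ and $m_n$. For a function $u$ depending on $n$, write $u\in\Sigma(w)$ if
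$$|D^ru|\le C_r\,w\,(\lambda/m_n)^r\quad\text{for all }r\ge0 .$$
Weights multiply under products. If $v\in\Sigma(m_n)$, then right composition with $\mathrm{id}+v$ preserves each $\Sigma(w)$, by the chain rule and Lemma 2.1(a).

Both $g_n-\mathrm{id}$ and $g_{n+1}-\mathrm{id}$ lie in $\Sigma(m_n)$. For $r=0$ this is Lemma 2.1(b), and for $r=1$ it is (Y2). For $r\ge2$ it follows from (Y1) and (2.3), since $M_n^{(r-1)/2}\le\lambda^r$. By composition, $g_n^l-\mathrm{id}$ and $g_{n+1}^l-\mathrm{id}$ lie in $\Sigma(m_n)$ for $0\le l\le N$.

With $v=g_n-\mathrm{id}$, the operator
$$\nabla u=u\circ g_n-u=v\int_0^1Du\circ(\mathrm{id}+tv)\,dt$$
maps $\Sigma(w)$ into $\Sigma(\lambda w)$. Thus $\nabla^k\mathrm{id}\in\Sigma(\lambda^{k-1}m_n)$ for $k\ge1$. Newton's interpolation polynomial
$$P_x(t)=\sum_{k=0}^N\binom tk(\nabla^k\mathrm{id})(x)$$
satisfies $P_x(l)=g_n^l(x)$ for $0\le l\le N$, and
$$|P_x^{(k)}(t)|\le C\lambda^{k-1}m_n(x)\qquad(k\ge1,\ 0\le t\le N). \tag{3.3}$$

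Let $c_0,\dots,c_N$ be the numbers such that $P'(0)=\sum c_lP(l)$ for all polynomials of degree at most $N$. Then $\sum c_l=0$, and Taylor's formula gives
$$\Big|u'(0)-\sum c_lu(l)\Big|\le C\sup_{[0,N]}|u^{(N+1)}| \tag{3.4}$$
for every smooth $u$. Define the periodic function
$$V_n(x)=P_x'(0)=\sum c_l\,\big(g_n^l(x)-x\big).$$
Then $V_n=v+O(\lambda m_n)$, so $|V_n|=m_n(1+O(\lambda))$. Both $V_n$ and $V_{n+1}$ lie in $\Sigma(m_n)$.

**Step 2: almost invariance.** Let $0\le j\le q_{n+1}$ and $u=f^j\circ P_x$. Then $u(l)=g_n^l(f^jx)$. By (Y1), (2.3), (3.3) and Lemma 2.1(a), each term in the chain rule for $u^{(N+1)}$ is bounded by
$$C\,Df^j(x)\,(\lambda/m_n(x))^{k-1}\,m_n(x)^k\lambda^{N+1-k}=C\lambda^NDf^j(x)\,m_n(x).$$
So (3.4) gives
$$V_n(f^jx)=Df^j(x)\,V_n(x)\,\big(1+O(\lambda^N)\big). \tag{3.5}$$

**Step 3: consecutive levels.** Let $\phi=V_{n+1}/V_n\in\Sigma(1)$. Use (3.5) at levels $n$ and $n+1$ with $j=q_n$. It gives $\phi(g_n^lx)=\phi(x)+O(\lambda^N)$ for $0\le l\le N$. The function $u=\phi\circ P_x$ satisfies $u^{(N+1)}=O(\lambda^{N+1})$, so (3.4) yields
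$$|D\phi|\le C\lambda^N/m_n .$$

Put $\delta=M_{n+1}/M_n\le1$. By Lemma 2.1(c), $|\phi|\le C\delta$. Hence the function $t\mapsto\phi(x+tm_n(x))-\phi(x)$ is $O(\min\{\lambda^N,\delta\})$ on $[0,1]$, and its derivatives are bounded. By (I), for $1\le r\le r_0$,
$$m_n^r|D^r\phi|\le C\min\{\lambda^N,\delta\}^{1-\epsilon}\le C\lambda^{N\epsilon}\delta^{1-2\epsilon}\le CM_n^{r}\delta^\theta .$$
Since $|\phi|$ is comparable to $m_{n+1}/m_n\le2\delta$, we obtain
$$m_{n+1}^r\frac{|D^r\phi|}{|\phi|}\le CM_n^r\,\delta^{r-1+\theta}\le CM_{n+1}^{\theta r}.$$
Therefore $|D^r\log|\phi||\le C(M_{n+1}^\theta/m_{n+1})^r$ for $1\le r\le r_0$.

**Step 4: summation.** Put $\kappa_n=M_n^\theta/m_n\ge1$. For a fixed large $n_0$ and $n_0\le k\le n$, Lemma 2.1(c) gives
$$\kappa_k\le2(M_n/M_k)^{1-\theta}\kappa_n ,$$
and $M_n/M_k$ decays geometrically in $n-k$. Summing the estimate of Step 3 over the levels from $n_0$ to $n-1$ gives
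$$|D^r\log|V_n||\le C\kappa_n^r\qquad(1\le r\le r_0). \tag{3.6}$$
In particular $|DV_n|\le CM_n^\theta$, which proves (3.2).

**Step 5: conclusion.** Write
$$\log Df^j=\log|V_n|\circ f^j-\log|V_n|+e .$$
By (3.5), $e=O(\lambda^N)$. By (Y1), Step 1 and Lemma 2.1(b), $D^re=O(m_n^{-r})$ for every $r$. So (I), applied at scale $m_n(x)$, gives $|D^re|\le C\lambda^{N\epsilon}m_n^{-r}\le C\kappa_n^r$ for $1\le r\le r_0$.

Now induct on $r\le r_0$. If (3.1) holds at orders below $r$, then $|D^df^j|\le C\,Df^j\,\kappa_n^{d-1}$ for $1\le d\le r$. Also $\kappa_n(f^jx)Df^j(x)\approx\kappa_n(x)$. The chain rule and (3.6) then give $|D^r(\log|V_n|\circ f^j)|\le C\kappa_n^r$. This proves (3.1) at order $r$. ∎

## 4. Proof of Theorem B

Suppose $|D^kf|\le A^kk!^s$ for $k\ge1$. Fix $\theta\in(a,1)$, and fix $c_0\in(0,\frac1{16}]$ with $8Ac_0^{s-1}\le\frac12$. Put
$$\Delta=M_n^{-a},\qquad \nu=\lfloor c_0\Delta\rfloor .$$

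**Lemma 4.1.** *For large $n$, all $x$ and $0\le j\le q_{n+1}$,*
$$|D^\nu f^j(x)|\le3\,\nu!\,Df^j(x)\,\big(\Delta\, m_n(x)\big)^{1-\nu}.$$

*Proof.* Fix an integer $r\ge2$ with $(r+1)(\theta-a)\ge2$. For large $n$ we have $\nu>r$. For $0\le i\le q_{n+1}$ put $x_i=f^ix$ and $\ell_i=Df^i(x)m_n(x)$. By Lemma 2.1(b) and (2.4),
$$\ell_i\le2M_n,\qquad\sum_{i<q_{n+1}}\ell_i\le2 .$$
Consider three families of Taylor polynomials at $z=0$, all tangent to the identity:

* $T_i$, of degree $\nu$, for the map $z\mapsto(f(x_i+\ell_iz)-x_{i+1})/\ell_{i+1}$;
* $S_i$, of degree $r$, for the same map;
* $Q_i$, of degree $r$, for the map $z\mapsto(f^i(x+\ell_0z)-x_i)/\ell_i$.

The coefficient of $z^k$ in $T_i$ is at most $CA^kk!^{s-1}\ell_i^{k-1}$ in modulus. By (3.1) and (2.3), that of $Q_i$ is at most $CM_n^{\theta(k-1)}$. In particular, for large $n$ and complex $z$,
$$|Q_i'(z)-1|\le\tfrac12\qquad(|z|\le3\Delta). \tag{4.1}$$

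We claim that
$$|T_i\circ Q_i-Q_{i+1}|\le C_*\ell_i\qquad(|z|\le2\Delta). \tag{4.2}$$

First, on $|z|\le4\Delta$,
$$|T_i-S_i|\le C\sum_{k=r+1}^\nu A^kk!^{s-1}\ell_i^{k-1}(4\Delta)^k .$$
The ratio of consecutive terms is at most $8A\nu^{s-1}M_n^{1-a}\le8Ac_0^{s-1}\le\frac12$. So the sum is at most
$$C\ell_i^r\Delta^{r+1}\le C\ell_iM_n^{(r+1)(1-a)-2}\le C\ell_i .$$

Second, $S_i\circ Q_i-Q_{i+1}$ consists of the terms of degree greater than $r$ in $(S_i-\mathrm{id})\circ Q_i$. The latter polynomial is $O(\ell_iM_n^{-2\theta})$ on $|z|\le M_n^{-\theta}$. By Cauchy's estimates, on $|z|\le2\Delta$ those terms sum to
$$O\big(\ell_iM_n^{-2\theta+(r+1)(\theta-a)}\big)=O(\ell_i).$$
Since $|Q_i|\le3\Delta$ on $|z|\le2\Delta$, this proves (4.2).

Let $|z_0|\le\Delta$. Suppose $z_i$ has been defined and $|z_i|\le2\Delta$. By (4.1) and (4.2), the map
$$z\mapsto z-Q_{i+1}(z)+T_i(Q_i(z_i))$$
is a contraction of the disc $|z-z_i|\le2C_*\ell_i$ into itself. Its fixed point $z_{i+1}$ satisfies $Q_{i+1}(z_{i+1})=T_i(Q_i(z_i))$. The total displacement is at most $4C_*\le\Delta$, so the construction continues up to $i=q_{n+1}$.

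Since $Q_0=\mathrm{id}$, the polynomial $F=T_{j-1}\circ\dots\circ T_0$ satisfies $|F(z_0)|=|Q_j(z_j)|\le3\Delta$. By Cauchy's estimate, $|F^{(\nu)}(0)|\le3\,\nu!\,\Delta^{1-\nu}$. Finally, $F$ has the same $\nu$-jet at 0 as the rescaled map $f^j$, so $F^{(\nu)}(0)=D^\nu f^j(x)\,\ell_0^\nu/\ell_j$. ∎

*Proof of Theorem B.* We first find $z$ such that, on $J=J_n(z)$,
$$\max_Jm_{n+1}\le(1+CM_n^{1/2})\min_Jm_{n+1}+Ce^{-c\Delta}m_n(z). \tag{4.3}$$

*Case 1: $m_{n+1}$ is monotone on some $J_n(z)$.* By Lemma 2.1(b) and (Y2), $m_{n+1}\circ g_n\approx m_{n+1}$. Applying this twice compares the values at the two endpoints, and gives (4.3).

*Case 2: $Dm_{n+1}$ vanishes in the interior of every $J_n(z)$.* Fix any $z$. Let $K$ be the union of the adjacent intervals $J_n(g_n^{2l}z)$, $0\le l\le\nu-2$. It consists of $2\nu-2$ intervals with endpoints $g_n^iz$ and $g_n^{i+1}z$. Since $\nu=o(M_n^{-\theta})$, (3.2) shows inductively that each has length at most $2m_n(z)$. So $|K|\le4\nu m_n(z)$, and $m_n\ge m_n(z)/2$ on $K$.

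The function $Dm_{n+1}=\pm(Dg_{n+1}-1)$ has $\nu-1$ distinct zeros in $K$. The remainder formula for polynomial interpolation and Lemma 4.1 give
$$\sup_K|Dm_{n+1}|\le\frac{|K|^{\nu-1}}{(\nu-1)!}\sup_K|D^\nu g_{n+1}|\le C\nu\Big(\frac{8\nu}\Delta\Big)^{\nu-1}\le C\nu2^{-\nu}.$$
This gives (4.3) again.

Now put $\rho=m_{n+1}/m_n$. By (2.5) and Lemma 2.1, for every $x$ there is $y\in J$ with $\rho(x)\approx m_{n+1}(y)/m_n(z)$. So (4.3) implies
$$\max\rho\le(1+CM_n^{1/2})\min\rho+Ce^{-c\Delta}.$$
Since $\int_0^1 m_k\,d\mu_f=\beta_k$, we have $\min\rho\le\alpha_{n+1}\le\max\rho$. The theorem follows. ∎

## 5. Proof of Theorem C

Write $|u|_\sigma$ for the supremum of $|u|$ on the strip $|\mathrm{Im}\,z|<\sigma$.

**Lemma 5.1.** *Let $f$ be $G^s$. There are $\kappa>0$ and, for all large real $L$, entire maps $f_L$, real on $\mathbb R$ and with $f_L-\mathrm{id}$ periodic, such that $|f-f_L|\le e^{-2L}$ on $\mathbb R$ and, for $\sigma=\kappa L^{1-s}$,*
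$$|D^rf_L|_\sigma\le C_r\quad(r\ge1),\qquad|f_{L'}-f_L|_\sigma\le e^{-2L}\quad(L\le L'\le2L).$$

*Proof.* The Fourier coefficients of $f-\mathrm{id}$ are $O(e^{-c|l|^a})$. Put $A=12/c$, and define $f_L$ by truncating the series at $|l|\le(AL)^s$. If $\kappa$ is small, then $2\pi|l|\sigma\le\frac c2|l|^a$ for all $|l|\le(2AL)^s$. All the claims follow, since $\sum_{|l|>(AL)^s}e^{-c|l|^a/2}=O(e^{-3L})$. ∎

Assume that $\alpha\in\mathcal R_s$ and that $H$ is a $C^1$ diffeomorphism. Then $m_n$ is uniformly comparable to $\beta_n$, and there is $B$ with $B^{-1}\le Df^j\le B$ for all $j$.

**Parameters.** Fix $0<\eta<\min\{\frac1{100},1-a\}$, and let $q=q_n$ be large. Until $q$ is fixed at the end, constants are independent of $q$ and of the step $k$. Set
$$\varepsilon_0=q^{-3/2},\qquad\varepsilon_{k+1}=\varepsilon_k^{11/10},\qquad L_k=\log(1/\varepsilon_k),$$
$$d_k=\min\{q^{-\eta},\kappa'L_k^{1-s}\},\qquad\sigma_k=3\sum_{i\ge k}d_i,\qquad N_k=L_k/d_k .$$
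Here $\kappa'\in(0,1)$ is independent of $q$, and so small that $4B\sigma_k\le\kappa L_k^{1-s}$. Since $\min\{u,v\}\le\sqrt{uv}$, we have $\sigma_0\le Cq^{-\eta/2}$.

For large $q$ and all $k$,
$$d_k^{-1}\le\varepsilon_k^{-1/100},\qquad|e^{2\pi il\alpha}-1|^{-1}\le\varepsilon_k^{-2/3}\quad(0<|l|\le N_k). \tag{5.1}$$
The first bound follows from the definitions. For the second, recall that $|e^{2\pi il\alpha}-1|^{-1}\le q_j$ when $0<|l|<q_j$. There are two cases.

* If $d_k=q^{-\eta}$, then $L_k^{s-1}\le q^\eta$. So $N_k\le q^{\eta/(1-a)}<q$, and $q=\varepsilon_0^{-2/3}\le\varepsilon_k^{-2/3}$.
* Otherwise $N_k=L_k^s/\kappa'$. Choose $j$ with $q_j\le N_k<q_{j+1}$. Since $\alpha\in\mathcal R_s$, we have $\log q_{j+1}=o(N_k^a)=o(L_k)$ as $q\to\infty$, uniformly in $k$.

We construct maps $K_k$, holomorphic on the strip of width $\sigma_k$, that restrict to circle diffeomorphisms and satisfy on that strip
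$$\big|\log|DK_k|\big|\le\log(2B)+\sum_{i<k}\varepsilon_i^{1/4},\qquad|E_k|\le\varepsilon_k, \tag{5.2}$$
where $E_k=f_{L_k}\circ K_k-K_k\circ R_\alpha$. For large $q$ the first bound gives $(4B)^{-1}\le|DK_k|\le4B$. So $K_k$ takes values in the strip where Lemma 5.1 applies with $L=L_k$.

**The first map.** Put $h_*=\frac1q\sum_{0\le j<q}(f^j-j\alpha)$ and $K_*=h_*^{-1}$. Then $B^{-1}\le DK_*\le B$, and
$$h_*\circ f-h_*-\alpha=(f^q-\mathrm{id}-q\alpha)/q=O(q^{-2}).$$
Hence $f\circ K_*-K_*\circ R_\alpha=O(q^{-2})$. By Proposition 3.1 at level $n-1$, we have $D^rh_*=O(q^\epsilon)$ for every $r\ge1$ and $\epsilon>0$. The same bounds follow for $K_*$.

Define $K_0$ by truncating the Fourier series of $K_*-\mathrm{id}$ at $|l|\le1/\sigma_0$. The coefficients with $l\neq0$ are $O(q^\epsilon|l|^{-r})$ for all $r,\epsilon$, and $1/\sigma_0\ge cq^{\eta/2}$. Therefore
$$\|K_0-K_*\|_{C^1}=O(q^{-2}),\qquad|D^rK_0|_{\sigma_0}=O(q^\epsilon)\quad(r\ge1).$$
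In particular $DK_0(x+iy)=DK_*(x)+o(1)$ on the strip. This gives the first bound in (5.2).

By Lemma 5.1, $E_0=O(q^{-2})$ on $\mathbb R$, and $|D^rE_0|_{\sigma_0}=O(q^\epsilon)$ for $r\ge1$. By (I), $D^rE_0=O(q^{-7/4})$ on $\mathbb R$ for each $r$. Taylor's formula in the imaginary direction, to a fixed order $r\ge6/\eta$, gives $|E_0|_{\sigma_0}=O(q^{-7/4})$. So $|E_0|_{\sigma_0}\le\varepsilon_0$ for large $q$.

**The inductive step.** Drop the index $k$. Put
$$u=\frac E{DK\circ R_\alpha},\qquad u^*=\sum_{0<|l|\le N}\hat u(l)e^{2\pi ilz},\qquad w=\sum_{0<|l|\le N}\frac{\hat u(l)\,e^{2\pi ilz}}{e^{2\pi il\alpha}-1}.$$
Then $w\circ R_\alpha-w=u^*$. On the strip of width $\sigma-d$, the bound $|u|_\sigma\le C\varepsilon$ and (5.1) give
$$|u^*|\le\frac{C\varepsilon}d,\qquad|u-\hat u(0)-u^*|\le\frac{C\varepsilon^2}d,\qquad|w|\le\frac{C\varepsilon^{1/3}}d,\qquad|Dw|\le\frac{C\varepsilon^{1/3}}{d^2}.$$
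In particular $|w|+|u^*|\le d$ and $|Dw|\le\varepsilon^{3/10}$. So $K_{k+1}=K\circ(\mathrm{id}+w)$ is defined on the strip of width $\sigma-3d=\sigma_{k+1}$, restricts to a circle diffeomorphism, and satisfies the first bound in (5.2).

On the strip of width $\sigma-d$, Cauchy's estimates give $|DE|\le\varepsilon/d$ and $|D^2K|\le C/d$. Hence, on the strip of width $\sigma_{k+1}$,
$$\begin{aligned}
f_L\circ K_{k+1}-K_{k+1}\circ R_\alpha
&=E(z+w)-\big[K(z+\alpha+w+u^*)-K(z+\alpha+w)\big]\\
&=DK(z+\alpha)\,(u-u^*)+O(\varepsilon^{4/3}d^{-3})\\
&=\hat u(0)\,DK(z+\alpha)+O(\varepsilon^{13/10}).
\end{aligned}$$

The map $K_{k+1}^{-1}\circ f\circ K_{k+1}$ has rotation number $\alpha$, so it agrees with $R_\alpha$ at some real point. At that point the left side above is at most $\varepsilon^2$ in modulus, by Lemma 5.1. Therefore $\hat u(0)=O(\varepsilon^{13/10})$. Replacing $f_{L_k}$ by $f_{L_{k+1}}$ adds an error of at most $\varepsilon^2$. So $|E_{k+1}|\le C\varepsilon^{13/10}\le\varepsilon_{k+1}$, which completes the induction.

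**Convergence.** Now fix $q$. We have $|K_{k+1}-K_k|_{\sigma_{k+1}}\le\varepsilon_k^{1/4}$ and $\sigma_{k+1}\ge cL_k^{1-s}$. Since $\max\{L,|l|L^{1-s}\}\ge|l|^a$, the $l$-th Fourier coefficient of $K_{k+1}-K_k$ has modulus at most
$$\exp\big(-L_k/4-c|l|L_k^{1-s}\big)\le\varepsilon_k^{1/8}e^{-c'|l|^a}.$$
So $K_k$ converges, with all derivatives, to a $G^s$ map $K_\infty$ with $DK_\infty\ge1/(4B)$ and $f\circ K_\infty=K_\infty\circ R_\alpha$. By uniqueness of the linearization, $H$ is $G^s$.

If $f$ is analytic, take $f_L=f$ and add $q^{-\eta}$ to every $\sigma_k$. We still have $\sigma_0\le Cq^{-\eta/2}$, so for large $q$ all the $K_k$ take values in a fixed strip where $f$ is holomorphic with bounded derivatives. The same proof applies, and $K_\infty$ is holomorphic on the strip of width $q^{-\eta}$. ∎

## 6. Sufficiency in Theorem A

Let $\alpha\in\mathcal H_s$, and let $f$ be $G^s$ with rotation number $\alpha$. The sequence $X_n=1/M_{n-1}$ grows at least geometrically. So Theorem B gives $\gamma>0$ and a summable positive sequence $(\eta_n)$ such that, for $n\ge n_0$,
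$$\Big|\frac{m_n}{m_{n-1}}-\alpha_n\Big|\le\eta_n\max\big\{\alpha_n,\ e^{-(\gamma X_n)^a}\big\}. \tag{6.1}$$
Explicitly, take $\gamma^a=c/2$ and $\eta_n=CX_n^{-1/2}+Ce^{-cX_n^a/2}$. It follows that
$$X_{n+1}\ge(1+\eta_n)^{-1}X_n\min\big\{1/\alpha_n,\ e^{(\gamma X_n)^a}\big\}.$$

Put $Y_n=\gamma X_n\prod_{k\ge n}(1+\eta_k)^{-1}$. Then $Y_{n+1}\ge\Phi_n(Y_n)$. So the test sequence with $t_{n_0}=Y_{n_0}$ satisfies $t_n\le Y_n\le\gamma X_n$ for $n\ge n_0$.

This test sequence has finitely many defects. Hence for large $n$ the maximum in (6.1) equals $\alpha_n$, and
$$\Big|\frac{m_n/\beta_n}{m_{n-1}/\beta_{n-1}}-1\Big|\le\eta_n .$$
Thus $m_n/\beta_n$ converges uniformly to a positive continuous function. But
$$\frac{m_n(H(x))}{\beta_n}=\frac{H(x+(-1)^n\beta_n)-H(x)}{(-1)^n\beta_n}$$
converges to $DH$ in the sense of distributions. So $H$ is a $C^1$ diffeomorphism. By (2.2) and Theorem C, it is $G^s$.

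This proves (1)⇒(2). The implication (2)⇒(3) is trivial.

## 7. Necessity in Theorem A

Put $b=1/(s-1)$. Let $\zeta(x)=\exp(-x^{-b})$ for $x>0$, and $\zeta(x)=0$ for $x\le0$. It is classical that $|D^k\zeta|\le A_0^kk!^s$ on $\mathbb R$ for some $A_0=A_0(s)$; this follows from Cauchy's estimate on discs $|z-x|\le cx$. Put $A=2A_0+1$ and
$$\|u\|=\sup_{k\ge0}\frac{\sup|D^ku|}{A^kk!^s}.$$
Constants in this section depend only on $s$.

The next lemma starts from an interval of small invariant measure. By a small perturbation that keeps the rotation number, it produces a long interval of measure $\beta_n$, however small $\beta_n$ is.

**Lemma 7.1.** *There are $T_0\ge2$ and $C_1>0$ with the following property. Let $\phi$ and $f_*$ be $G^s$ circle diffeomorphisms with $|D\phi-1|\le\frac14$, and suppose that $f=\phi\circ f_*$ has rotation number $\alpha$. Let $n\ge2$ and $T\ge T_0$. Suppose that some interval $I$ satisfies*
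$$|I|\ge T^{a-1},\qquad\mu_f(I)\le T\beta_{n-1}|I|. \tag{7.1}$$
*Then there is a periodic function $\psi$ with $\|\psi\|\le1/T$ such that $\tilde f=(\phi+\psi)\circ f_*$ is a diffeomorphism with rotation number $\alpha$, and:*

(a) *some interval $\tilde I$ has $\mu_{\tilde f}(\tilde I)=\beta_n$ and $|\tilde I|\ge\exp(-C_1T^a)$;*

(b) *$|\mu_{\tilde f}(J)-\mu_f(J)|\le5\beta_{n-1}$ for every bounded interval $J$.*

*Proof.* Write $p=p_n$, $q=q_n$ and $\ell=T^{a-1}$. Take $T_0\ge4A$ so large that $\ell<\frac38$.

After subdividing $I$ into equal parts and keeping one of least measure, we may assume $\ell\le|I|\le2\ell$. Then $\mu_f(I)\le2T^a\beta_{n-1}$. So any $q$ consecutive points of an $f$-orbit have at most $N=3T^a$ representatives modulo 1 in $I$.

Let $W=[w_0,w_1]=\phi^{-1}(I)$, so that $\frac45\ell\le|W|<1$. Let $W'$ be the middle half of $W$.

**Step 1: two nonnegative perturbations.** For $\xi\in W'$, let $Z(\xi)$ be the set of points of $W$ congruent modulo 1 to some $\phi^{-1}f^{-i}\phi(\xi)$ with $0\le i<q$. It has at most $N$ elements. Put
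$$\chi(x)=\zeta(x-w_0)\,\zeta(w_1-x),\qquad P_\xi(x)=\prod_{z\in Z(\xi)}\Big(\frac{x-z}{|W|}\Big)^2 .$$
We have $|D^k\chi|\le(2A_0)^kk!^s$. Since $\ell^{-b}=T^a$, we also have $\chi\ge e^{-CT^a}$ on $W'$. On $W$,
$$|D^kP_\xi|\le(2N/|W|)^k\le(8T)^k\le k!^s\exp\big(s(8T)^a\big).$$

Let $\psi_\xi$ be the periodic extension of $e^{-C_2T^a}\chi P_\xi$. By Leibniz's rule, $\|\psi_\xi\|\le1/(2T)$ if $C_2$ is large enough. The function $\psi_\xi$ is nonnegative, and it vanishes at $\phi^{-1}f^{-i}\phi(\xi)$ for $0\le i<q$.

For $z\in[0,1]$ we have $\int_0^1\log(1/|x-z|)\,dx\le2$. So the function $-\log P_\xi$, which is nonnegative on $W$, has mean at most $8N$ on $W'$. By Fubini's theorem there are $\xi,\xi'\in W'$ with
$$-\log P_\xi(\xi')-\log P_{\xi'}(\xi)\le16N .$$
Hence, for a suitable $C_1$,
$$\psi_\xi(\xi')\ge\delta,\qquad\psi_{\xi'}(\xi)\ge\delta,\qquad\text{where }\delta=e^{-C_1T^a}.$$

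**Step 2: keeping the rotation number.** If $M_n\ge\delta$ for $f$, take $\psi=0$. So assume $M_n<\delta$. Assume also that $n$ is even; for odd $n$, reverse the sign of the perturbation and the inequalities below. Then
$$0<f^q-\mathrm{id}-p<\delta .$$

For $\tau\in[0,1]$ and $0\le i\le q$, put
$$F_\tau=(\phi+\psi_\xi-\tau\psi_{\xi'})\circ f_*,\qquad x_i=f^{i-q}\phi(\xi),\qquad y_i=f^{i-q}\phi(\xi').$$
Each $F_\tau$ is a diffeomorphism, since $A/T\le\frac14$. For $1\le i\le q$, the point $f_*(x_{i-1})=\phi^{-1}(x_i)$ is a zero of $\psi_\xi$. Likewise $f_*(y_{i-1})$ is a zero of $\psi_{\xi'}$. Therefore
$$F_\tau(x_{i-1})\le x_i,\qquad F_\tau(y_{i-1})\ge y_i. \tag{7.2}$$
At the last step we have the stronger bounds $F_\tau(x_{q-1})\le x_q-\tau\delta$ and $F_\tau(y_{q-1})\ge y_q+\delta$. Since $F_\tau$ is increasing,
$$F_1^q(x_0)\le x_q-\delta<x_0+p,\qquad F_\tau^q(y_0)\ge y_q+\delta>y_0+p+\delta .$$

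So the rotation number of $F_1$ is at most $p/q<\alpha$. That of $F_0$ is at least $\alpha$, because $F_0\ge f$. By continuity, some $\tilde f=F_\tau$ has rotation number $\alpha$. The interval $\tilde I=[y_0,\tilde f^q(y_0)-p]$ satisfies (a).

**Step 3: the invariant measure.** Let $h$ and $\tilde h$ be the inverses of the linearizations of $f$ and $\tilde f$, and let $U=\tilde h-h$, a periodic function. By (7.2), $U(y_i)\le U(y_{i-1})$. Since $y_q>y_0+p$ and $h(y_q)=h(y_0)+p+\beta_n$, we have $U(y_q)\ge U(y_0)-\beta_n$. So $U$ oscillates by at most $\beta_n$ on the set $Y=\{y_0,\dots,y_q\}+\mathbb Z$.

Consecutive points $y<y'$ of $Y$ satisfy $h(y')-h(y)\le2\beta_{n-1}$. Since $h$ and $\tilde h$ are increasing,
$$U(y)-2\beta_{n-1}\le U\le U(y')+2\beta_{n-1}\quad\text{on }[y,y'].$$
Thus the oscillation of $U$ on $\mathbb R$ is at most $5\beta_{n-1}$. This is (b). ∎

*Proof of (3)⇒(1).* Let $\alpha\notin\mathcal H_s$, and take a test sequence with infinitely many defects. Let $n_1<n_2<\cdots$ be all its defects from some index on. Fix $\gamma>0$ with $C_1\gamma^a\le1-a$, and put
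$$\tau_i=t_{n_i},\qquad T_i=\gamma\tau_i/i .$$
By (2.1), if $n_1$ is large enough then $T_i\ge T_0$ for all $i$, and $\sum A/T_i\le\frac14$.

Choose an analytic conjugate $f_*$ of $R_\alpha$ whose invariant density is at most $T_1\beta_{n_1-1}$ on $I_0=[0,\frac12]$. Starting from $f_0=f_*$, apply Lemma 7.1 successively to $f_{i-1}$, with $(I,n,T)=(I_{i-1},n_i,T_i)$. This produces diffeomorphisms
$$f_i=(\mathrm{id}+\psi_1+\dots+\psi_i)\circ f_*,\qquad\|\psi_i\|\le1/T_i,$$
with rotation number $\alpha$, and intervals $I_i$ with
$$\mu_{f_i}(I_i)=\beta_{n_i},\qquad|I_i|\ge\exp\big(-(1-a)\,i^{-a}\tau_i^a\big). \tag{7.3}$$

We check that the next step is always allowed. The bound on $D\phi$ holds because $\sum A/T_i\le\frac14$. Since $T_i\ge2$, we have $T_{i+1}\ge\tau_{i+1}/\tau_i$. So (2.1) gives
$$T_{i+1}\ge e^{\tau_i^a},\qquad T_{i+1}\beta_{n_{i+1}-1}\ge e^{\tau_i^a}\beta_{n_i}.$$
Together with (7.3), these imply the two inequalities in (7.1).

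The limit $f=(\mathrm{id}+\sum\psi_i)\circ f_*$ is a $G^s$ diffeomorphism with rotation number $\alpha$. By unique ergodicity, $\mu_{f_k}\to\mu_f$ weakly, and $\mu_f$ has no atoms. So Lemma 7.1(b) gives
$$\mu_f(I_i)\le\beta_{n_i}+5\sum_{m\ge n_i}\beta_m\le21\beta_{n_i}.$$
On the other hand, (7.3) and (2.1) give $|I_i|\ge\beta_{n_i}^{\,i^{-a}}$. Thus $H$ maps an interval of length at most $21\beta_{n_i}$ onto one of length at least $\beta_{n_i}^{\,i^{-a}}$. Since $i^{-a}\to0$, the map $H$ is not Hölder continuous with any positive exponent. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem D

**(1)** Suppose that a test sequence has infinitely many defects $n_1<n_2<\cdots$. Put $\tau_i=t_{n_i}$ and $v_i=\log(1/\beta_{n_i-1})$. After enlarging $c$, the hypothesis and (2.1) give, for large $i$,
$$\tau_i^a<\log(1/\beta_{n_i})\le v_i^c .$$
By (2.1) again, $\tau_{i+1}\beta_{n_{i+1}-1}\ge\beta_{n_i}$ for large $i$. Therefore
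$$v_{i+1}\le\log\tau_{i+1}+v_i^c\le cs\log v_{i+1}+v_i^c ,$$
and so $v_{i+1}\le2v_i^c$ for large $i$. Hence $\log\tau_i\le cs\log v_i$ grows at most exponentially in $i$. This is impossible, because $\tau_i\to\infty$ and $\log\tau_{i+1}\ge\exp(a\log\tau_i)$ for large $i$.

**(2)** The inclusion in $\mathcal R_s$ is (2.2). If $\alpha\in\mathcal H_s$, then by Theorems A and C every analytic diffeomorphism with rotation number $\alpha$ is analytically linearizable. That is, $\alpha\in\mathcal H$. Finally, $G^{s'}\subset G^s$ for $s'<s$, so property (3) of Theorem A passes from $s$ to $s'$.

**(3)** Take $u_3$ large, and define $u_{i+1}=\exp(iu_i^a)$ for $i\ge3$. Let $\Gamma=(1+\sqrt5)/2$, and put
$$n_3=0,\qquad n_{i+1}=n_i+\big\lceil(i-2)u_i^a/\log\Gamma\big\rceil .$$
Define $\alpha$ by its partial quotients:
$$\lfloor1/\alpha_{n_i}\rfloor=\lceil\exp(i^2u_i^a)\rceil,\qquad\lfloor1/\alpha_n\rfloor=1\ \text{ for all other }n .$$
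Up to an absolute constant factor, the product $S_i=\prod_{n_i<n<n_{i+1}}\alpha_n^{-1}$ equals $\Gamma^{n_{i+1}-n_i}$. So it is comparable to $\exp((i-2)u_i^a)=u_{i+1}^{1-2/i}$.

*The number $\alpha$ is not in $\mathcal H_s$.* Take the test sequence with $t_0=u_3$. If $t_{n_i}\le u_i$, then
$$t_{n_{i+1}}\le u_ie^{u_i^a}S_i\le Cu_ie^{(i-1)u_i^a}\le u_{i+1}.$$
By induction $t_{n_i}\le u_i$ for all $i$. So every $n_i$ is a defect.

*It is in $\mathcal H_{s'}$ for $1<s'<s$.* Any test sequence $(t'_n)$ for $s'$ tends to infinity. So it has only finitely many defects outside $\{n_i\}$. Thus, for large $i$,
$$t'_{n_{i+1}}\ge S_i=u_{i+1}^{1-o(1)},\qquad\text{whereas}\qquad\log(1/\alpha_{n_{i+1}})=u_{i+1}^{a+o(1)} .$$
Since $1/s'>a$, only finitely many of the $n_i$ are defects. Hence $\alpha\in\mathcal H_{s'}$, and $\alpha\in\mathcal H$ by (2).

*It is in every $\mathcal R_{s''}$.* We have $\log\log(1/\alpha_{n_{i+1}})=O(iu_i^a)$ and $\log q_{n_{i+1}}\ge i^2u_i^a$. All the other partial quotients equal 1. So $\log q_{n+1}=q_n^{o(1)}$. ∎
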